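# Recolouring graphs with no $K_t$ minor using linearly many colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $k\ge Ct$, any two proper $k$-colourings of a $K_t$-minor-free graph are connected by single-vertex recolourings, with each vertex recoloured $O(t)$ times. In particular, they are Kempe equivalent. This proves the linear form of a 1981 conjecture of Las Vergnas and Meyniel, answering a question of Bonamy, Heinrich, Legrand-Duchesne and Narboni. The previous bound was $O(t\sqrt{\log t})$. We also prove that $Ct$-connected $K_t$-minor-free graphs have at most $t^{1+o(1)}$ vertices, and we answer a question of Norin and Postle.

## 1. Introduction

All colourings are proper. A *Kempe change* swaps two colours on one component of the subgraph induced by those colours. A *recolouring step* changes the colour of one vertex and keeps the colouring proper. Every recolouring step is a Kempe change.

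### Previous results

Las Vergnas and Meyniel [LM] conjectured that all $t$-colourings of a $K_t$-minor-free graph are equivalent under Kempe changes. Bonamy, Heinrich, Legrand-Duchesne and Narboni [BHLN] showed that this fails even with $(3/2-\varepsilon)t$ colours. They asked whether it holds with $Ct$ colours for an absolute constant $C$ [BHLN, Question 1.7].

To my knowledge, the best previous upper bounds come from degeneracy. The $k$-colourings of a $d$-degenerate graph are Kempe equivalent if $k>d$ [LM]. They are connected by recolouring steps if $k\ge d+2$ [DFFV, CHJ], and by linearly many steps if $k\ge 2d+2$ [BP]. The maximum degeneracy of $K_t$-minor-free graphs is $\Theta(t\sqrt{\log t})$ [K, T].

For the *existence* of colourings, this barrier has been broken. After the bounds $O(t\log\log t)$ of Delcourt and Postle [DP] and $O(t\log\log\log t)$ of Liu and Luo [LL], Norin and Steiner [NS] proved that $O(t)$ colours suffice. OpenAI [O] proved the same for list colouring, and Postle and Wood [PW] obtained the constants 200 and 219, respectively.

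These theorems do not say how to move away from a given colouring. Indeed, single-vertex recolouring fails for lists of linear size. Take a $K_t$-minor-free graph of minimum degree $\Omega(t\sqrt{\log t})$, give all vertices different colours, and let each list consist of the colours on the closed neighbourhood. Other list colourings exist, but no step is possible.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. If $G$ has no $K_t$ minor and $k\ge Ct$, then any $k$-colouring of $G$ can be transformed into any other by recolouring steps, with each vertex recoloured at most $Ct$ times. In particular, all $k$-colourings of $G$ are Kempe equivalent.

The number of colours is optimal up to the value of $C$, which we do not optimise. The proof does not use the linear Hadwiger theorem. It reduces to small graphs through the following result.

**Theorem 2.** There is an absolute constant $C$ such that, for all large $t$ and every $K_t$-minor-free graph $G$:

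- **(a)** if $G$ is $Ct$-connected, then $|G|\le t\exp((\log\log t)^2)$;
- **(b)** if $G$ is $Ct\log\log t$-connected, then $|G|\le t(\log t)^{10}$.

For linear connectivity, Böhme, Kawarabayashi, Maharry and Mohar [BKMM] bounded $|G|$ by a function of $t$ arising from the graph minor structure theorem. Norin and Postle [NP] obtained the bound $t(\log t)^{O(1)}$ for connectivity $\Omega(t(\log t)^\beta)$ with $\beta>1/4$. They asked for which $\beta>0$ this holds, and also proposed the weaker conclusion $|G|\le t^{1+o(1)}$ [NP, Question 8.1]. By (b), the answer is every $\beta>0$. By (a), the weaker conclusion holds even for $\beta=0$.

### Method

The starting point is the star contraction of Liu and Luo [LL]: sacrifice the colour of a star's centre in order to identify leaves that can share a colour. We apply this idea to a prescribed colouring. We sample some colour classes, and use vertices of the other classes as centres of subdivided stars that identify vertices within a sampled class. If most vertices see almost every colour, these contractions produce a clique minor of linear order (Section 3). Hence a small $K_t$-minor-free graph can be peeled into a few layers of vertices with many available colours, and this lets us empty a colour class (Section 4).

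Sections 5 and 6 prove Theorem 2. The recursive assembly of a clique minor there follows Postle's scheme as used in [DP], and the separator argument is in the spirit of [PRS]. Section 7 proves Theorem 1, using the look-ahead idea of [BP].

## 2. Quoted results

Logarithms are natural, $|G|$ is the number of vertices of $G$, and $N(X)$ is the set of vertices outside $X$ with a neighbour in $X$. Throughout, $t$ is sufficiently large and $\ell=\log t$. This loses nothing in Theorem 1, since we may enlarge $C$. All implied constants are absolute.

**(F1)** [K] A nonempty graph with at least $3.2\,t\sqrt\ell\,|G|$ edges has a $K_t$ minor.

**(F2)** [NP, Theorem 3.2] A $K_t$-minor-free bipartite graph with sides $A,B$ has at most $O(t\sqrt{\ell|A||B|})+t(|A|+|B|)$ edges. Consequently, if it has at least $3t|A|$ edges, then $|A|=O(\ell|B|)$.

**(F3)** [DP] There is an integer $C_1\ge1$ such that, for every integer $\kappa\ge t$, every nonempty $K_t$-minor-free graph with at least $C_1\kappa|G|$ edges has a $\kappa$-connected subgraph with at most $C_1^2t\ell^3$ vertices.

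**(F4)** [NP, Lemma 7.1] If a nonempty graph $G$ has minimum degree at least $6\kappa$, then there are a nonempty set $X$ with $|N(X)|\le3\kappa$ and a matching $M$ of $N(X)$ into $X$ such that $G[X\cup N(X)]/M$ is $\kappa$-connected.

**(F5)** [BT] In a $22j$-connected graph, any $j$ disjoint pairs of vertices can be joined by disjoint paths.

Let $T$ be an independent set of at least two vertices, called *terminals*. It is *$\kappa$-element-connected* if no set of fewer than $\kappa$ non-terminals separates two terminals. In that case the following two statements hold.

**(F6)** [HO; see also CK] Any edge between non-terminals can be either deleted or contracted so that $T$ remains $\kappa$-element-connected.

**(F7)** [CS; see also CK] There are $\lfloor c_0\kappa/\log|T|\rfloor$ trees that contain $T$ and are disjoint outside $T$. Here $0<c_0\le1$ is absolute.

Hypergraphs may have parallel edges. An edge *crosses* a vertex bipartition if it meets both sides. We use Menger's theorem for edge-disjoint paths in hypergraphs, and the Gomory–Hu theorem for symmetric submodular functions in the following form.

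**(F8)** [GR] Every hypergraph admits a tree on its vertex set such that, for each tree edge $uv$, the bipartition defined by $uv$ is a minimum $u$–$v$ cut.

## 3. Star contractions

**Lemma 3.** Let $q$ be large. Let $B,A_1,\dots,A_q$ be disjoint vertex sets in a graph $G$, and put $A=\bigcup_i A_i$. Suppose that $B\ne\emptyset$ and $8|A|\le|B|\le q^{1.01}$. Suppose also that each vertex of $B$ has a neighbour in all but at most $\sqrt q$ of the sets $A_i$. Then $G$ has a clique minor of order at least $10^{-6}q$.

**Proof.** By passing to a subgraph, assume that $G$ is bipartite with sides $A,B$, and that each vertex of $B$ has at most one neighbour in each $A_i$. We call the indices $i$ colours. Put
$$n=|B|,\qquad h=\lceil q^{0.9}\rceil,\qquad m=\lfloor q/300\rfloor.$$

**Step 1: sampling colours.** Given $I\subseteq[q]$, call the vertices of $\bigcup_{i\in I}A_i$ *main* and the other vertices of $A$ *spare*. For a set $\Sigma$ of pairs from $B$, let $Y(\Sigma)$ be the set of main vertices whose neighbourhoods contain at least $h^2$ pairs of $\Sigma$. Let $\operatorname{sp}(\Sigma)$ be the number of spare vertices whose neighbourhoods contain at least one pair of $\Sigma$.

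We claim that there is a set $I$ with $q/300\le|I|\le q/100$ such that
$$|Y(\Sigma)|\le \frac{\operatorname{sp}(\Sigma)}{100}+\frac q{1000}\qquad\text{for every }\Sigma. \tag{1}$$

Put each colour in $I$ independently with probability $1/200$. Fix a set $\Sigma_0$ of at most $q^{0.23}$ pairs, and let $y_i$ count the vertices of $A_i$ whose neighbourhoods contain a pair of $\Sigma_0$. These neighbourhoods are disjoint, so $y_i\le q^{0.23}$. The variable
$$\sum_{i\in I}y_i-\frac1{100}\sum_{i\notin I}y_i$$
has nonpositive mean. By Hoeffding's inequality, it exceeds $q/1000$ with probability at most $\exp(-\Omega(q^{0.54}))$. There are $\exp(O(q^{0.23}\log q))$ choices of $\Sigma_0$. So we can fix $I$ of the required size for which none of these events occurs.

Now let $\Sigma\ne\emptyset$ be arbitrary, and sample $\lfloor q^{0.23}\rfloor$ pairs from it independently. Since $h^2/n^2\ge q^{-0.22}$, the neighbourhood of a given vertex of $Y(\Sigma)$ contains no sampled pair with probability at most $\exp(-q^{0.01}/2)$. Thus some sample $\Sigma_0$ has a pair inside each of these neighbourhoods. The inequality for this $\Sigma_0$ gives (1).

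**Step 2: an extremal partition.** A *division* is a set $W\subseteq B$ with a partition $\mathcal Q$ of $W$ into cells of size less than $m$. Let $\operatorname{cr}(\mathcal Q)$ count the spare vertices with neighbours in two different cells. Let $\mu(W)$ count the main vertices with more than $h$ neighbours in $W$. Choose a division $(W_0,\mathcal Q_0)$ minimising
$$\Phi(W,\mathcal Q)=|B\setminus W|+4\mu(W)+\operatorname{cr}(\mathcal Q),$$
and put $z=\operatorname{cr}(\mathcal Q_0)$.

The division of $B$ into singletons has $\Phi\le4|A|\le n/2$, so $|W_0|\ge n/2$. Hence at least $0.49qn$ edges join $W_0$ to spare vertices. At most $zn+m|A|$ edges do so. It follows that
$$z\ge q/3. \tag{2}$$

**Step 3: the contraction process.** We maintain a set $W\subseteq W_0$, two partitions $\mathcal C,\mathcal D$ of $W$, a set of *used* spare vertices, and disjoint connected sets called *clusters*. Initially $W=W_0$, $\mathcal C=\mathcal Q_0$ and $\mathcal D=\{W_0\}$, no vertex is used, and each main vertex is a cluster by itself. A vertex removed from $W$ is also removed from both partitions.

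At any time, we use the following notation.

- $\Gamma$ is the graph on $W$ in which two vertices are adjacent if they have a common unused spare neighbour.
- $\Sigma$ is the set of pairs that, at some time so far, have lain in two different cells of $\mathcal C$.
- $Y=Y(\Sigma)$. Note that $\Sigma$ and $Y$ only grow.

Put $\beta=q^{-0.02}$. Perform the following operations, in any order, until none applies.

- **(O1)** Suppose that $b,b'\in W$ have a common unused spare neighbour $a$, and that for some $i\in I$ they have neighbours in $A_i\cap Y$ lying in different clusters. Unite these two clusters and $\{b,a,b'\}$ into one cluster. Mark $a$ as used, and remove $b,b'$ from $W$.
- **(O2)** Suppose that a cell of $\mathcal C$ or $\mathcal D$ is the disjoint union of sets $S_1,Z,S_2$, where $S_1,S_2$ are nonempty, no edge of $\Gamma$ joins them, and $|Z|\le\beta\min(|S_1|,|S_2|)$. Remove $Z$ from $W$, and replace the cell by $S_1,S_2$ in that partition.
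- **(O3)** If $S\subseteq W$ satisfies $\mu(W)-\mu(W\setminus S)>|S|/4$, remove $S$ from $W$.
- **(O4)** Call a main neighbour $a$ of $b\in W$ *stray for $b$* if $a\notin Y$ and $a$ has at most $h$ neighbours in the $\mathcal C$-cell of $b$. If more than $q^{0.95}$ vertices are stray for $b$, remove $b$ from $W$.

Each operation shrinks $W$ or refines a partition, so the process stops. Clusters remain disjoint from $W$, and each contains main vertices of only one colour. We now bound the cost of the operations.

Let $u$ be the number of applications of (O1). Each unites two clusters meeting the final set $Y$, so $u\le|Y|$. Operation (O2) never separates two neighbours of an unused spare vertex. Thus $\operatorname{sp}(\Sigma)\le z+u$ and $\operatorname{cr}(\mathcal D)\le u$ at the end. By (1) and (2),
$$u\le\frac{z+u}{100}+\frac{3z}{1000},\qquad\text{and so}\qquad u\le z/50.$$

In (O2), charge $\beta$ to each vertex on the smaller side. Its cell shrinks by a factor of at least two. Hence (O2) removes at most $2\beta n\log_2n=o(q)$ vertices in total.

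Each main vertex $a$ is stray in fewer than $4h$ applications of (O4). Otherwise, let $b_1,\dots,b_{4h}$ be the first vertices removed in such applications. For $j\le h$, just before $b_j$ is removed, at least $2h$ later members of this list lie outside its $\mathcal C$-cell. So $a\in Y$ once $b_h$ has been removed, and $a$ is never stray again, a contradiction. Therefore (O4) removes at most $4h|A|/q^{0.95}=o(q)$ vertices.

Finally, (O3) does not increase $|B\setminus W|+4\mu(W)$, and no operation increases $\mu(W)$. From now on, all notation refers to the final state. We have
$$\Phi(W,\mathcal D)\le\Phi(W_0,\mathcal Q_0)-z+3u+o(q)<\Phi(W_0,\mathcal Q_0).$$
By minimality, $(W,\mathcal D)$ is not a division. So some cell $D\in\mathcal D$ has at least $m$ vertices.

**Step 4: an almost complete bipartite minor.** Every cell of either partition induces a subgraph of $\Gamma$ of diameter at most $\rho=q^{0.03}$. Otherwise this subgraph contains two disjoint balls of radius $\lfloor\rho/2\rfloor$. Grow the smaller ball from its centre, one layer at a time. Since (O2) does not apply, each layer multiplies its size by more than $1+\beta$. But $(1+\beta)^{\lfloor\rho/2\rfloor}>n$, a contradiction.

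No edge of $\Gamma$ joins different cells of $\mathcal D$, so $D$ is a union of cells of $\mathcal C$. Fix $b_0\in D$ and order these cells by their distance from $b_0$ in $\Gamma$. Let $S$ be the union of the shortest initial segment containing at least $m$ vertices. Then $m\le|S|<2m$. A shortest path from $b_0$ to a chosen cell passes only through chosen cells. Hence every $b\in S$ is joined to $b_0$ by a path of length at most $2\rho$ in $\Gamma[S]$.

Discard a colour $i\in I$ if some vertex of $A_i$ has more than $h$ neighbours in $W$ but at most $h$ in $W\setminus S$. Since (O3) does not apply, at most $|S|/4<m/2$ colours are discarded. Let $I'$ be the set of remaining colours of $I$, so $|I'|\ge m/2$.

Let $i\in I'$ and $a\in A_i\setminus Y$. Since $S$ is a union of cells of $\mathcal C$,
$$|N(a)\cap S|\cdot|N(a)\cap(W\setminus S)|<h^2.$$
As $i$ was not discarded, this forces $|N(a)\cap S|\le h$. So $a$ is stray for each of its neighbours in $S$.

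Call $i\in I'$ *defective at* $b\in S$ if $b$ has no neighbour in $A_i\cap Y$. Since (O4) does not apply, at most $q^{0.95}+\sqrt q$ colours are defective at each $b$. Let $I''$ consist of the colours of $I'$ that are not defective at $b_0$. Then $|I''|\ge m/3$. For $i\in I''$, let $Z_i$ be the cluster containing the neighbour of $b_0$ in $A_i$.

Fix $b\in S$ and a path of length at most $2\rho$ from $b_0$ to $b$ in $\Gamma[S]$. At most $q^{0.99}$ colours are defective somewhere on it. For any other $i\in I''$, the $A_i$-neighbours of consecutive vertices of the path lie in the same cluster, because (O1) does not apply. Thus $b$ has a neighbour in $Z_i$.

Contracting the sets $Z_i$ gives a bipartite minor with sides $S$ and $I''$, in which each vertex of $S$ has at most $q^{0.99}$ non-neighbours in $I''$.

**Step 5: the clique minor.** Choose $\lfloor m/900\rfloor$ disjoint 300-element subsets of $I''$ uniformly at random. A given $b\in S$ has no neighbour in a given subset with probability $O(q^{-3})$. It fails to be adjacent to the whole subset with probability $O(q^{-0.01})$. By the union bound and Markov's inequality, we can choose the subsets so that:

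- every vertex of $S$ has a neighbour in every subset;
- at least half of the subsets have at least $|S|/2$ common neighbours.

Give each subset of the latter kind its own common neighbour. The resulting stars are disjoint and pairwise adjacent, and there are at least $10^{-6}q$ of them. ∎

## 4. Recolouring small graphs

Put
$$x=\exp((\log\ell)^2),\qquad q=10^6t,\qquad p=21q.$$
Call a graph *small* if it has no $K_t$ minor and has at most $xt$ vertices.

**Lemma 4.** Any $p$-colouring of a small graph can be transformed by recolouring steps, within the same $p$ colours, into one in which some colour is unused. Each vertex is recoloured at most once.

**Proof.** Fewer than $t$ colour classes have more than $x$ vertices. Choose $20q$ colours whose classes have at most $x$ vertices each. We work only with these colours and the subgraph $H$ they induce. Let $\varphi$ be the initial colouring.

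For $R\subseteq V(H)$, call $v\in R$ *loose in $R$* if more than $\sqrt q$ colours are absent from $N(v)\cap R$. At least half of the vertices of any nonempty $R$ are loose. Otherwise, let $A_1,\dots,A_q$ be the $q$ smallest colour classes within $R$, and let $B$ consist of the non-loose vertices of $R$ outside their union $A$. Then $|A|\le|R|/20$ and $9|R|/20\le|B|\le xt\le q^{1.01}$. Lemma 3 gives a $K_t$ minor, a contradiction.

Let $R_1=V(H)$, and obtain $R_{j+1}$ by removing the loose vertices of $R_j$. For $d=\lceil\log_2x\rceil+1$ we have $|R_d|\le t$, so all vertices of $R_d$ are loose and $R_{d+1}=\emptyset$. The vertices of $R_j\setminus R_{j+1}$ have *level* $j$.

Fix a colour $c$. We build a forest whose roots are the vertices of colour $c$. To process a vertex $v$ of level $j$, choose a *target* colour $\tau(v)$ that is absent from $\varphi(N(v)\cap R_j)$ and differs from $c$ and from all earlier targets. The children of $v$ are its neighbours of $\varphi$-colour $\tau(v)$. Process every vertex that enters the forest.

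The targets are distinct and differ from $c$, so no vertex enters twice. Also $\tau(v)\ne\varphi(v)$, because $\varphi(v)$ is $c$ or an earlier target. There are at most $x$ roots, and each vertex has at most $x$ children, all of smaller level. The forest therefore never has more than
$$dx^d=\exp(O((\log\ell)^4))<\sqrt q-1$$
vertices. Hence a target is always available.

Now give the vertices of the forest their targets, in increasing order of level. When $v$ is recoloured, its neighbours of original colour $\tau(v)$ have already moved, and no other vertex has received $\tau(v)$. So every step is proper. At the end, $c$ is unused. ∎

**Corollary 5.** Let $H$ be a small graph.

1. $H$ is $p$-colourable.
2. Given a colouring of $H$ and a set $Q$ of at least $2p$ colours, we can make $p$ colours of $Q$ unused by recolouring steps that involve only colours of $Q$. Each vertex is recoloured at most $p$ times.

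**Proof.** Apply Lemma 4 repeatedly to the subgraph induced by $p$ colours currently in use. For (1), start with all colours distinct. For (2), choose the $p$ colours from $Q$; at most $p$ applications are needed. ∎

## 5. From a highly connected graph to a hypergraph

In Sections 5 and 6, $k\ge t$ is an integer connectivity parameter, and $w=\lfloor t/\ell^5\rfloor$.

For an edge set $F$ of a hypergraph, let $V(F)$ be the union of its edges. Call $F$ *connected* if it is nonempty and forms a connected hypergraph on $V(F)$. We say that $F$ *covers* the vertices of $V(F)$. A *packing* is a family of pairwise disjoint connected edge sets.

For a packing $\mathcal F$, define a bipartite graph $J(\mathcal F)$. One side is $\mathcal F$, and the other consists of $w$ copies of each vertex of the hypergraph. A copy of $v$ is adjacent to $F$ if $F$ covers $v$. We will use the following observation.

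> **(∗)** We may assign to each vertex $v$ up to $w$ members covering $v$, and contract a different copy of $v$ into each. In the resulting minor of $J(\mathcal F)$, each member assigned to $v$ is adjacent to every other member covering $v$.

**Proposition 6.** There is an absolute constant $C_2$ with the following property. Let $N\ge2$, and let $G$ be a $C_2k$-connected $K_t$-minor-free graph with $|G|>C_2Nt\ell^4$. Then there is a hypergraph $\mathcal H$ on $N$ vertices, with all edges of size at least two, such that:

- **(H1)** $\mathcal H$ is $k$-edge-connected and has maximum degree at most $8k$;
- **(H2)** $J(\mathcal F)$ has no $K_t$ minor, for every packing $\mathcal F$ in $\mathcal H$.

**Proof. Step 1: many highly connected subgraphs.** Take a maximal family of disjoint $200k$-connected subgraphs, each with at most $C_1^2t\ell^3$ vertices. Let $Z$ be the union of their vertex sets. By (F3), $G-Z$ has at most $200C_1k|G-Z|$ edges. If $C_2\ge800C_1$, then at least $3t|G-Z|$ edges join $G-Z$ to $Z$. By (F2), $|G|=O(\ell|Z|)$. So for large $C_2$ the family has at least $2N$ members. Keep $2N$ of them, $H_1,\dots,H_{2N}$.

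**Step 2: few attachment vertices.** Let $V_0=V(G)\setminus\bigcup_iV(H_i)$. For $P\subseteq\bigcup_iV(H_i)$, obtain $G_P$ from $G[V_0\cup P]$ by adding terminals $x_1,\dots,x_{2N}$, where $x_i$ is adjacent to $P_i=P\cap V(H_i)$. If $P=\bigcup_iV(H_i)$, the terminals are $k$-element-connected. Choose $P$ minimal with this property. We claim that
$$|P|\le8kN. \tag{3}$$

Consider separations $(L,R)$ of $G_P$ with no terminal in $L\cap R$, with $x_1\in R$, and with some terminal in $L$. Each has $|L\cap R|\ge k$. Call it *tight* if equality holds. Its *trace* is the set of terminals in $L$. By minimality, every vertex of $P$ lies in the separator $L\cap R$ of a tight separation.

Suppose that tight separations $(L,R)$ and $(L',R')$ have intersecting traces $A,A'$. Then $(L\cap L',R\cup R')$ and $(L\cup L',R\cap R')$ each have order at least $k$, and their orders sum to $2k$. So both are tight. Their traces are $A\cap A'$ and $A\cup A'$, and their separators together contain $L\cap R$.

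We now use standard uncrossing. Two sets *overlap* if they intersect and neither contains the other. Let $\mathcal L$ be a maximal family of pairwise non-overlapping traces of tight separations. Then $|\mathcal L|\le4N$. If $A$ overlaps $A'\in\mathcal L$, then each of $A\cap A'$ and $A\cup A'$ overlaps fewer members of $\mathcal L$ than $A$ does.

For $v\in P$, choose a tight separation with $v$ in its separator whose trace overlaps as few members of $\mathcal L$ as possible. By the last two paragraphs it overlaps none, so it belongs to $\mathcal L$.

Fix $A\in\mathcal L$ and put $P_A=\bigcup_{x_i\in A}P_i$. A set meeting all paths from $P_A$ to $P\setminus P_A$ in $G[V_0\cup P]$ separates $A$ from the other terminals in $G_P$. By Menger's theorem there are $k$ disjoint such paths, and we may take them to have no internal vertex in $P$. Every tight separator with trace $A$ meets all $k$ paths, and so lies in their union. These separators therefore contain at most $2k$ vertices of $P$ altogether. Summing over $\mathcal L$ proves (3).

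**Step 3: the hypergraph.** By (3), we may renumber so that $|P_i|\le8k$ for $i\le N$. Take the graph
$$G-\bigcup_{i\le N}\bigl(V(H_i)\setminus P_i\bigr)$$
together with the terminals $x_1,\dots,x_N$. These terminals are still $k$-element-connected. Indeed, after fewer than $k$ non-terminals are deleted, a passage through $x_j$ in $G_P$ with $j>N$ can be replaced by a path in what remains of $H_j$.

Apply (F6) until the non-terminals are independent. Each non-terminal $e$ then corresponds to a connected set $B_e\subseteq V(G)$, and these sets are disjoint. Regard $e$ as the edge $\{i\le N:B_e\cap P_i\ne\emptyset\}$, and discard edges of size less than two. The resulting hypergraph $\mathcal H$ on $[N]$ satisfies (H1).

**Step 4: realising packings.** We show that each $J(\mathcal F)$ is a minor of $G$. Fix $i\le N$.

First we find $w$ disjoint connected sets in $H_i-P_i$, each of size $O(\ell^4)$ and each containing a neighbour of every vertex of $P_i$. Suppose that $P_i$ and at most $t$ further vertices have been deleted from $H_i$. The remaining graph $H'$ is connected, and every vertex of $H_i$ has at least $t$ neighbours in it. Since $|H_i|=O(t\ell^3)$, random sampling gives a set of $O(\ell^4)$ vertices of $H'$ containing a neighbour of every vertex of $H_i$. A dominating set in a connected graph can be made connected by at most tripling its size. As $w\cdot O(\ell^4)<t$, we can repeat this $w$ times. These sets represent the copies of $i$.

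Let $H''$ be what remains of $H_i-P_i$. It is $191k$-connected. Choose two neighbours in $H''$ for each vertex of $P_i$, all distinct. For each $F\in\mathcal F$, list the vertices of $P_i\cap\bigcup_{e\in F}B_e$. Join consecutive vertices in each list by a path in $H''$ between their chosen neighbours, using each chosen neighbour as an end at most once. At most $8k$ paths are needed, so by (F5) they can be chosen disjoint.

Do this for every $i\le N$. Represent $F$ by $\bigcup_{e\in F}B_e$ together with its joining paths. All the representing sets are connected and disjoint, and they have the required adjacencies. This proves (H2). ∎

We also need (F7) for hypergraphs.

> **(F7′)** If $|T|\ge2$ and no two vertices of $T$ can be separated by deleting fewer than $\kappa$ edges, then there is a packing of $\lfloor c_0\kappa/\log|T|\rfloor$ members, each covering $T$.

To obtain this, apply (F7) to the incidence graph, with each hypergraph vertex outside $T$ replaced by $\lceil\kappa\rceil$ twins.

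**Proof of Theorem 2(b).** Put $N=\lceil t/w\rceil=O(\ell^5)$ and $k=\lceil t\log N/c_0\rceil=O(t\log\ell)$. If $G$ is $C_2k$-connected and $|G|>t\ell^{10}$, then Proposition 6 applies. By (F7′), there is a packing $\mathcal F$ of $t$ members, each covering all $N$ vertices. Assign each member to a vertex, with at most $w$ members per vertex. By (∗), $J(\mathcal F)$ has a $K_t$ minor, contrary to (H2). ∎

## 6. Linear connectivity

We now prove Theorem 2(a). Put
$$r=30000,\qquad s=\binom r2,\qquad k=\lceil200s/c_0\rceil\,t,\qquad N=\left\lceil\exp\bigl((\log\ell)^2/2\bigr)\right\rceil.$$
Then $k=O(t)$, $N=t^{o(1)}$, and $C_2Nt\ell^4\le t\exp((\log\ell)^2)$. By Proposition 6, it suffices to derive a contradiction from an $N$-vertex hypergraph $\mathcal H$ as in that proposition.

For an edge set $X$, call two vertices *$X$-equivalent* if they cannot be separated in $\mathcal H-X$ by deleting fewer than $k/8$ edges. This is an equivalence relation.

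**Lemma 7.** There are at most $1+\ell^7|X|/k$ classes of $X$-equivalence.

**Proof.** Suppose there are $m\ge2$ classes. In the tree given by (F8) for $\mathcal H-X$, contract the tree edges whose cuts have size at least $k/8$. The nodes of the resulting tree are exactly the classes. At least $m/2$ of them have degree at most two. For each such class $C$, fewer than $k/4$ edges of $\mathcal H-X$ meet both $C$ and its complement.

For each such $C$, fix $v_C\in C$ and take $k$ edge-disjoint paths in $\mathcal H$ from $v_C$ to a vertex outside $C$. Stop each path at its first edge that belongs to $X$ or is not contained in $C$. At least $3k/4$ of the paths end with an edge of $X$. All their earlier edges lie inside $C$ and do not belong to $X$.

For $e\in X$, let $F_e$ consist of $e$ and the edges of all these paths, over all $C$, that end with $e$. The sets $F_e$ form a packing, and each $v_C$ is covered by at least $3k/4\ge3t$ of them. By (H2), we may apply (F2) to the copies of the vertices $v_C$ and the members of this packing. This gives $wm/2=O(\ell|X|)$, so $m\le\ell^7|X|/k$. ∎

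**Lemma 8.** For every $\rho\ge\ell^{100}$, there is a set $X$ of $O(kN\rho^{-1/5})$ edges such that each component of $\mathcal H-X$ has at most $\rho$ vertices.

**Proof.** It suffices to prove the following claim.

*Every subhypergraph with $u\ge\ell^{100}$ vertices has a set of at most $ku^{4/5}$ edges whose deletion leaves components of order at most $0.999u$.*

Indeed, apply the claim repeatedly to components of order $u>\rho$, charging $ku^{-1/5}$ to each of their vertices. The charges to a vertex increase geometrically, so they total $O(k\rho^{-1/5})$.

Suppose that the claim fails for a subhypergraph $\mathcal H'$. By (H1), it has at most $4ku$ edges. Put $D=u^{1/5}\ell^2$. We first show:

> **(†)** After any set of at most $ku^{4/5}/2$ edges is deleted from $\mathcal H'$, some ball of radius $D$ contains more than $0.999u$ vertices.

Put $\gamma=u^{-1/5}/8$. In the remaining hypergraph, grow a ball from any vertex, and let $E_j$ be the set of edges contained in the ball of radius $j$. Stop at the first $j$ with $|E_{j+1}|\le(1+\gamma)|E_j|$. Then $j=O(\gamma^{-1}\log(ku))\le D$, and at most $\gamma|E_j|$ edges leave the ball. Delete those edges, set the ball aside, and repeat. In total this deletes at most $4\gamma ku=ku^{4/5}/2$ further edges. Since the claim fails, one of the balls has more than $0.999u$ vertices. This proves (†).

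Put $g=\lfloor\sqrt u\rfloor$ and $y=\lceil t\ell/g\rceil$. Then $y\le w$ and $t\ell\le gy\le2t\ell$. Arrange $g^2$ vertices of $\mathcal H'$ in a $g\times g$ array. A ball as in (†) misses at most $0.01g^2$ entries. So at least $0.9g$ rows have at least $0.9g$ entries in the ball, and the same holds for columns.

We build a packing by *serving* rows and columns. While fewer than $0.9g$ rows have been served $y$ times, delete the edges already used and apply (†). Choose a row that has been served fewer than $y$ times and has at least $0.9g$ entries in the ball. Serve it by adding a connected set of at most $gD$ unused edges that covers these entries. We say that this member is *built for* those entries. Then do the same for columns. In total we use at most
$$2gy\cdot gD\le4t\ell^3u^{7/10}\le ku^{4/5}/2$$
edges, so (†) is always available.

Let $a(v)$ and $b(v)$ be the numbers of row members and column members built for the entry $v$. Both are at most $y$, and each has sum at least $0.81yg^2$ over the array. Since $(y-a(v))(y-b(v))\ge0$,
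$$\sum_va(v)b(v)\ge y\sum_v\bigl(a(v)+b(v)-y\bigr)\ge0.62\,y^2g^2.$$
A given row member and column member are counted together at no more than one entry. Assign to each entry the row members built for it. By (∗), we obtain a minor with at most $2gy$ vertices and at least $0.62y^2g^2$ edges. Its ratio of edges to vertices is at least $0.31t\ell$. This contradicts (F1) and (H2). ∎

**Proof of Theorem 2(a).**

**Step 1: a tree of classes.** Let $L$ be the least integer with $1000^L\ge\log\ell$. Then $10^L\le10(\log\ell)^{1/3}$. For $0\le j\le L+1$, put $\rho_j=N^{10^{-j}}$. We have $\log\rho_{L+1}\ge(\log\ell)^{5/3}/200$, so every $\rho_j$ exceeds any fixed power of $\ell$.

Taking cumulative unions of the sets from Lemma 8, we obtain
$$\emptyset=X_0\subseteq X_1\subseteq\dots\subseteq X_L,\qquad |X_j|=O(kN\rho_j^{-1/5}),$$
such that the components of $\mathcal H-X_j$ have at most $\rho_j$ vertices. Call the classes of $X_j$-equivalence *$j$-classes*. By Lemma 7, there are at most $N\rho_j^{-1/6}$ of them. The $(j+1)$-classes refine the $j$-classes, and there is a single $0$-class.

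Call an $L$-class *good* if it has more than $\rho_{L+1}$ vertices. For $j<L$, call a $j$-class *good* if it contains $s$ good $(j+1)$-classes lying in different components of $\mathcal H-X_{j+1}$.

The $0$-class is good. Otherwise, charge each vertex to its $j$-class for the largest $j$ at which this class is not good. Each $j$-class receives at most $s\rho_{j+1}=s\rho_j^{1/10}$ charges. This gives the contradiction
$$N\le\sum_{j=0}^LsN\rho_j^{-1/15}=o(N).$$

We therefore obtain a rooted tree of good classes, of depth $L$, in which each non-leaf has $s$ children. Distinct nodes at depth $j$ lie in different components of $\mathcal H-X_j$. For each leaf $C$, choose $T_C\subseteq C$ of size $\lceil t/w\rceil$. For each node $C$, choose $v_C\in C$, taking $v_C\in T_C$ if $C$ is a leaf.

**Step 2: dividing the edges.** Independently give each edge at most one label $(j,a)$, where $0\le j\le L$ and $a\in[s]$. The label $(j,a)$ has probability $\pi_j=2^{-j-1}/s$. Let $E_{j,a}$ be the set of edges outside $X_j$ with this label, and put $\kappa_j=\pi_jk/16$.

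Consider a bipartition crossed by at least $k/8$ edges of $\mathcal H-X_j$. By Chernoff's bound, it is crossed by fewer than $\kappa_j$ edges of $E_{j,a}$ with probability at most $\exp(-\pi_jk/64)=\exp(-t^{1-o(1)})$. There are at most $(L+1)s2^N$ such events, and $N=t^{o(1)}$. Fix a labelling for which none occurs. Then no two vertices of a $j$-class can be separated in the hypergraph with edge set $E_{j,a}$ by deleting fewer than $\kappa_j$ edges.

Put $t_j=10^{-4j}t$. For each leaf $C$ we have $\log|T_C|\le6\log\ell\le6\cdot1000^L$. So the choice of $k$ gives
$$\kappa_j\ge t_j\quad(0\le j\le L),\qquad \frac{c_0\kappa_L}{\log|T_C|}\ge t_L. \tag{4}$$

**Step 3: assembling the minor.** We give each node $C$ at depth $j$ an index set $I_C\subseteq[t]$ of size at most $t_j$. The root receives $[t]$. At a non-leaf $C$, split $I_C$ into $r$ nearly equal parts, and give the $s$ unions of two parts to the $s$ children. Each union has size at most $2t_j/r+2\le t_{j+1}$. Any two indices lie together in the index set of some leaf.

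Let $C'$ be the $a$-th child of a node $C$ at depth $j$. By (4) and Menger's theorem, $E_{j,a}$ contains edge-disjoint paths from $v_C$ to $v_{C'}$, one for each index in $I_{C'}$. If $v_C=v_{C'}$, take these paths to be empty. For each leaf $C$, (4) and (F7′) give disjoint connected subsets of $E_{L,1}$ covering $T_C$, one for each index in $I_C$.

All these edge sets are disjoint. Indeed, sets chosen in different applications either have different labels, or have the same label $(j,a)$ and lie in different components of $\mathcal H-X_j$.

Let $F_i$ be the union of the sets chosen for the index $i$. The nodes $C$ with $i\in I_C$ form a subtree containing the root and at least one leaf, so $F_i$ is connected. Thus $F_1,\dots,F_t$ form a packing.

For each leaf $C$ and each $i\in I_C$, assign $F_i$ to a vertex of $T_C$, with at most $w$ members per vertex. Any two indices share a leaf $C$, and both of their members cover $T_C$. By (∗) we obtain a $K_t$ minor, contrary to (H2). ∎

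**Corollary 9.** There is an integer $d=O(t)$ such that every nonempty $K_t$-minor-free graph has a nonempty vertex set $X$ with $|X|\le xt$ and $|N(X)|\le d$.

**Proof.** Let $\kappa=\lceil Ct\rceil$, with $C$ as in Theorem 2, and put $d=6\kappa$. If some vertex has degree less than $d$, let $X$ consist of that vertex. Otherwise, (F4) gives a set $X$ with $|N(X)|\le3\kappa$ and a $\kappa$-connected minor with $|X|$ vertices. Apply Theorem 2(a) to this minor. ∎

## 7. Proof of Theorem 1

Let $p$ be as in Section 4 and $d$ as in Corollary 9. Both are $O(t)$. Let the number of colours be $k\ge3p+3d$, and put $T=4p+6$. We show by induction on $|G|$ that any two $k$-colourings $\alpha,\alpha'$ of $G$ are joined by a sequence that recolours each vertex at most $T$ times. This is trivial for the empty graph.

Take $X$ from Corollary 9, and put $Y=N(X)$. By induction, there is a suitable sequence between the restrictions of $\alpha$ and $\alpha'$ to $G-X$. At most $dT$ of its steps recolour a vertex of $Y$. Split it into $T/2$ consecutive, possibly empty, blocks, each containing at most $2d$ such steps. Let $F_j$ be the set of colours that appear on $Y$ at any time during block $j$, including its start. Then $|F_j|\le3d$.

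The graph $G[X]$ is small. By Corollary 5(1), we can fix a partition of $X$ into $p$ independent sets, some possibly empty. To *park $X$ on* a set $P$ of $p$ colours means to give these independent sets distinct colours of $P$. If no colour of $P$ currently appears on $X\cup Y$, parking takes one proper step for each vertex of $X$.

Start from $\alpha$, and apply Corollary 5(2) to $G[X]$ with $Q=[k]\setminus\alpha(Y)$. The steps are proper in $G$, since they involve no colour appearing on $Y$. They produce a set $P_0$ of $p$ colours absent from $X\cup Y$. Park $X$ on $P_0$. So far each vertex of $X$ has been recoloured at most $p+1$ times. In the same way, there is a sequence starting from $\alpha'$ that parks $X$ on a set $P'$ disjoint from $\alpha'(Y)$.

For $j=1,\dots,T/2$, choose a set $P_j$ of $p$ colours disjoint from $F_j\cup P_{j-1}\cup P'$. This is possible because $k\ge3p+3d$. Park $X$ on $P_j$, and then perform block $j$. Its steps are proper in $G$, because $P_j\cap F_j=\emptyset$.

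After the last block, $G-X$ is coloured by $\alpha'$. Park $X$ on $P'$, using the same assignment of colours as in the sequence from $\alpha'$. Then reverse that sequence to reach $\alpha'$.

Vertices outside $X$ are recoloured at most $T$ times. Vertices of $X$ are recoloured at most
$$2(p+1)+T/2+1=T$$
times. This completes the induction. ∎

Two questions remain open. The first is the best constant in Theorem 1, which is at least $3/2$ by [BHLN]. The second is whether the bound in Theorem 2(a) can be lowered to $O(t\log t)$, which would match the examples in [NP].
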